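\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{que}[thm]{Question}

\newcommand{\cp}{\mathbb{CP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathbf{d}}

\begin{document}

\title[Equidistribution of rational curves]{Equidistribution of rational curves through random points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14N35, 14H50, 32U40, 53D45}
\keywords{Enumerative Geometry, Singularity, Equidistribution, Gromov-Witten Invariants, WDVV equation}

\begin{abstract}
We prove that a typical rational curve of degree $d$ through $3d-1$ random points of $\mathbb{CP}^2$ becomes uniformly distributed as $d\to\infty$: its normalized current of integration converges in probability to the Fubini-Study form. The same is true for curves with an $m$-fold point, and for curves of higher genus with singularities of arbitrary prescribed types, provided the genus and the total weight of the non-nodal singularities are $o(d/\log d)$. In this range we also determine the number of such curves up to a factor $e^{o(d)}$. The proof combines a family version of Kontsevich's recursion with a symplectic argument on the space of curves.
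\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kontsevich's recursion formula \cite{KM} computes the number $N_d$ of rational plane curves of degree $d$ through $3d-1$ generic points. It led to a lot of work on the following question:

\begin{que}\label{qu_count}
What is the number of such curves when singularities are prescribed and the number of points is lowered accordingly?
\end{que}

For a triple point, answers were given by Katz, Qin and Ruan \cite{KQR} and by Zinger \cite{Zi}, among others. Biswas, Chaudhuri, Choudhury, Mukherjee and Paul \cite{BCCMP} settled the case of an $m$-fold point by running Kontsevich's argument in a family of surfaces. The growth of $N_d$ is also understood. It was predicted by Di Francesco and Itzykson \cite{DFI}; complete expansions were obtained by Tian and Wei \cite{TW} and, for every fixed genus, by Guo, Tian and Xu \cite{GTX}.

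These results describe the number of solutions. In this paper we study the solutions themselves.

\begin{que}\label{qu_shape}
What does a typical curve counted by one of these formulas look like when $d$ is large?
\end{que}

The closest earlier result is the theorem of Shiffman and Zelditch \cite{SZ}, which says that the zero set of a Gaussian random polynomial is asymptotically uniformly distributed. Members of a complete linear system through random points also underlie Berman's approach to K\"ahler-Einstein metrics \cite{Be}. Both theories depend on having a \emph{linear} space of curves. Rational curves form a non-linear variety of dimension $3d-1$ in a linear system of dimension about $d^2/2$, and we know of no earlier equidistribution theorem for them.

Let us fix some notation. Let $\D_d$ be the projective space of plane curves of degree $d$. Consider the locus of reduced irreducible curves whose singular points have a given list of topological types. The closure $Z\subset\D_d$ of an irreducible component of such a locus will be called an \emph{equisingular family}. Its \emph{genus} $g$ is the geometric genus of a general member. Its \emph{weight} $w$ is obtained as follows: take the minimal embedded resolution of every singular point that is \emph{not a node}, and add up the multiplicities of the strict transforms of the curve at all the points that are blown up. Thus an ordinary $m$-fold point ($m\geq3$) contributes $m$, a cusp or a tacnode contributes $4$, and nodes contribute nothing. Kontsevich's problem is the case $g=w=0$.

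If $n=\dim Z$, then exactly $\deg Z$ curves of $Z$ pass through $n$ generic points. Let $\omega$ be the Fubini-Study form, normalized so that a line has area one; then $\omega^2$ is a probability measure. By a \emph{random curve of $Z$} we mean the result of picking $n$ independent points with law $\omega^2$, and then picking uniformly one of the $\deg Z$ curves through them. For a real $2$-form $\eta$ on $\cp^2$, put
\[
\Delta_\eta(C)\,:=\,\frac1d\int_C\eta\,-\,\int_{\cp^2}\eta\wedge\omega .
\]

\begin{mthm}\label{main}
Consider a sequence of equisingular families of degree $d\to\infty$ whose genus and weight satisfy $g+w=o(d/\log d)$, and let $C$ be a random curve of the family. Then $\frac1d[C]$ converges to $\omega$ in probability. In other words, for every continuous $2$-form $\eta$ and every $\delta>0$, the probability that $|\Delta_\eta(C)|>\delta$ tends to zero.
\end{mthm}

The types and the number of the singularities are allowed to vary with $d$. The condition on $w$ is optimal up to the logarithm, since the conclusion fails for an $m$-fold point with $m$ proportional to $d$ (Section \ref{remarks}).

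For rational curves we obtain a rate. Here and below, $\|\cdot\|_k$ is the $L^k$ norm of a random variable, and $c$ denotes a positive absolute constant that may change from line to line.

\begin{thm}\label{rate}
For every equisingular family of genus zero, every smooth $2$-form $\eta$ and every integer $k\geq1$,
\[
\|\Delta_\eta\|_{2k}\,\leq\,c\,k^{3/4}\,\|\eta\|_{C^2}\Big(\frac{1+w\log d}{d}\Big)^{1/4}.
\]
\end{thm}

Taking $k=3$ and summing over $d$, we obtain the following for any $\eta$ and $\delta$. For almost every infinite sequence of points, the proportion of the $N_d$ rational curves through the first $3d-1$ of them that have $|\Delta_\eta|>\delta$ tends to zero.

The proof also gives an asymptotic answer to Question \ref{qu_count}, for all singularity types at once.

\begin{thm}\label{count}
Under the hypothesis of Main Theorem \ref{main}, we have $\deg Z=N_d\,e^{o(d)}$. If $g=0$ and $d\geq 6w+2$, then $d^{-cw}N_d\leq\deg Z\leq d^{cw}N_d$.
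\end{thm}

\section{The idea behind the proof}

The expectation of $\Delta_\eta$ is zero, by unitary invariance. This says nothing about an individual curve, which might well gather near a random line or a random conic. We have to show that the symmetry is not broken in this way.

The law of a random curve turns out to be the volume form of a K\"ahler metric on $Z$. The group $SU(3)$ acts with a moment map, which sends a curve to $d$ times its centre of mass, suitably normalized. The Poisson bracket of two functions of the form $\Delta_\eta$ is $O(1/d)$. One integration by parts then shows that if the centre of mass is usually small, every $\Delta_\eta$ is usually small. This step, carried out in Section \ref{criterion}, is modelled on the Bogoliubov inequality used by Mermin \cite{Me} to exclude symmetry breaking in classical statistical mechanics.

The gain is that the centre of mass is accessible to intersection theory. As in the work of Duistermaat and Heckman \cite{DH}, its moments are equivariant intersection numbers. In our case they are counts of curves in a \emph{family} of projective planes. As in \cite{BCCMP}, such counts satisfy a family version of Kontsevich's recursion. In Section \ref{family} we extract a Gaussian bound from this recursion by induction, and pass to higher genus with Givental's formula.

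Finally, we do not need a separate recursion for each singularity. An equisingular family has small codimension in the Severi variety, and is cut out by equations of degree $O(d^2)$. By a weighted form of B\'ezout's theorem, passing to it costs a factor $e^{o(d)}$, which the Gaussian bound absorbs. This is done in Section \ref{singular}.

\section{An equivariant version of Kontsevich's recursion formula}\label{family}

\subsection{The space of curves}
Let $Z\subset\D_d$ be an irreducible closed subvariety of dimension $n\geq1$ whose general member is reduced. Over a smooth Zariski open subset $Z^\circ$, the normalization $\mathcal C\to Z^\circ$ of the universal curve is a smooth proper family, whose fibers are the normalizations of the curves. If $Z$ is invariant under a group of projective transformations, we take $Z^\circ$ invariant.

For a smooth form $\gamma$ on $\cp^2$, let $\pi_*\gamma$ be the form on $Z^\circ$ obtained by pulling back to $\mathcal C$ and integrating over the fibers. This commutes with the exterior derivative $\dd$. Linear combinations of products of forms $\pi_*\gamma$ will be called \emph{tautological}. We write $\|\gamma\|_\infty$ for the supremum of $|\gamma|$ on orthonormal frames, and define
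\[
H\,:=\,\pi_*(\omega^2).
\]

\begin{lmm}\label{basic}
The following hold.
\begin{enumerate}[\rm(i)]
\item $H$ is a K\"ahler form, and every $3$-form $\gamma$ satisfies $|\pi_*\gamma|_H^2\leq\frac d2\|\gamma\|_\infty^2$.
\item Tautological forms of top degree are integrable on $Z^\circ$, and $\int_{Z^\circ}\dd\theta=0$ for every tautological form $\theta$ of degree $2n-1$.
\item Exactly $\deg Z$ curves of $Z$ pass through $n$ generic points, and the law of a random curve of $Z$ is $H^n/\deg Z$.
\end{enumerate}
\end{lmm}

\begin{proof}
A nonzero tangent vector $v$ at $C\in Z^\circ$ gives a nonzero normal vector field $\nu$ along the smooth part of $C$. The form $H$ is closed and of type $(1,1)$, and $H(v,Jv)=2\int_C|\nu|^2\omega$. Also $|\pi_*\gamma(v)|\leq\|\gamma\|_\infty\int_C|\nu|\,\omega$. Since $C$ has area $d$, the Cauchy-Schwarz inequality gives (i).

Let $Z_m\subset Z\times(\cp^2)^m$ be the projective variety of curves with $m$ points on them. Up to sets of measure zero, it is the $m$-fold fiber power of $\mathcal C$. Hence
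\begin{equation}\label{fubini}
\int_{Z^\circ}\pi_*\gamma_1\wedge\dots\wedge\pi_*\gamma_m\,=\,\int_{Z_m}\gamma_1\boxtimes\dots\boxtimes\gamma_m .
\end{equation}
Integration over a projective variety is a closed current of order zero. This gives (ii).

The curves through a given point form a hyperplane in $\D_d$, and these hyperplanes have empty common intersection. So $n$ generic ones meet $Z$ in a finite subset of $Z^\circ$. They do so transversally, by generic smoothness of $Z_n\to(\cp^2)^n$. This map therefore has degree $\deg Z$. The joint law of the curve and the points is the pull-back of $(\omega^2)^{\boxtimes n}/\deg Z$ to $Z_n$, and integrating out the points gives (iii).
\end{proof}

For a traceless Hermitian $3\times3$ matrix $\xi$, let $h_\xi(z)=\langle\xi z,z\rangle/|z|^2$, and define a vector field $X_\xi$ on $\cp^2$ by $\iota_{X_\xi}\omega=\dd h_\xi$. These vector fields generate the action of $SU(3)$. If $Z$ is invariant, they also act on $Z^\circ$. Applying $\pi_*$ to the identity $\iota_{X_\xi}\omega^2=\dd(2h_\xi\omega)$, we get
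\begin{equation}\label{moment}
\iota_{X_\xi}H\,=\,\dd F_\xi,\qquad\text{where}\qquad F_\xi(C)\,:=\,2\int_Ch_\xi\,\omega .
\end{equation}
For $\xi=\mathrm{diag}(1,0,-1)$ we simply write $h$ and $F$. Note that $|F|\leq2d$. If $Z$ is $SU(3)$-invariant, then $F$ and $-F$ have the same law, because this $\xi$ is conjugate to $-\xi$. In particular $\E\,e^{sF}$ is nondecreasing for $s\geq0$.

Let $T=\mathbb C^*$ act on $\cp^2$ with weights $(1,0,-1)$, and let $s$ be the equivariant parameter. Let $L$ and $\zeta$ be the equivariant hyperplane classes of $\cp^2$ and $\D_d$. Then $L^3=s^2L$, and $L$ is represented by the equivariant form $\omega+sh$. The universal curve in $\D_d\times\cp^2$ has class $\zeta+dL$, and $(\zeta+dL)L^2$ pushes forward to $\zeta$. So if $Z$ is $T$-invariant, equation \eqref{fubini} gives, for $m=n+j$,
\begin{equation}\label{DH}
\int_Z\zeta^{m}\,=\,\int_{Z_m}(L^2)^{\boxtimes m}\,=\,\int_{Z^\circ}(H+sF)^{m}\,=\,\binom{n+j}{j}\,s^j\,\deg Z\cdot\E F^j .
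\end{equation}

\subsection{Recursive formula}
Let $V_{d,g}\subset\D_d$ be the closure of the locus of reduced irreducible curves of geometric genus $g$. When nonempty, it is irreducible of dimension $3d+g-1$, and its general member is nodal \cite{Ha}. For a random curve of $V_{d,0}$, define
\[
a_d\,:=\,\frac{N_d}{(3d-1)!}\qquad\text{and}\qquad a_{d,k}\,:=\,a_d\,\frac{\E F^{2k}}{(2k)!}\quad(k\geq0),
\]
and put $a_{d,-1}=0$.

\begin{prp}\label{recursion}
Write $n=3d-1+2k$ and $n_i=3d_i-1+2k_i$. Then
\begin{equation}\label{rec}
n(n-1)(n-2)\,a_{d,k}\,=\,d^2(n-2)\,a_{d,k-1}+\frac12\sum_{\substack{d_1+d_2=d,\ d_i\geq1\\ k_1+k_2=k,\ k_i\geq0}}d_1d_2\,b\;a_{d_1,k_1}a_{d_2,k_2},
\end{equation}
where $b:=d_1^2n_2+d_2^2n_1-(d_1n_2-d_2n_1)^2$.
\end{prp}

For $k=0$ this is Kontsevich's formula. The coefficient $b$ can be negative when $k>0$. Nevertheless, the recursion implies the following bound, which is the central estimate of the paper.

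\begin{thm}\label{gauss}
For all $d\geq1$ and $k\geq0$,
\begin{equation}\label{induct}
a_{d,k}\,\leq\,\frac{a_d}{k!}\Big(\frac{3d-2}{6}\Big)^k .
\end{equation}
Consequently, a random curve of $V_{d,0}$ satisfies $\E\,e^{sF}\leq e^{ds^2/2}$ for all real $s$.
\end{thm}

To state the version for higher genus, we recall the following from \cite{TW} and the main theorem of \cite{GTX}. There are constants $x_0\in\mathbb R$ and $a_\infty>0$ such that, as $d\to\infty$ with $g$ fixed,
\begin{equation}\label{asymp}
a_d\,\sim\,a_\infty\,d^{-7/2}e^{-dx_0}\qquad\text{and}\qquad\Big(\frac{\deg V_{d,g}}{(3d+g-1)!}\Big)^{1/d}\longrightarrow\,e^{-x_0}.
\end{equation}

\begin{thm}\label{gauss_g}
For every sufficiently small $s>0$ there is a constant $c_s$ such that, for all $d$ and $g$, a random curve of $V_{d,g}$ satisfies
\[
\frac{\deg V_{d,g}}{(3d+g-1)!}\;\E\,e^{sF}\,\leq\,(g+2)^{c_s(g+1)}\,e^{-dx_0+ds^2}.
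\]
\end{thm}

\subsection{Proofs of the recursion and the Gaussian bound}
Consider the positive degree part of the $T$-equivariant Gromov-Witten potential of genus $g$,
\[
\Gamma_g(q,t)\,:=\,\sum_{d\geq1,\,m\geq0}\big\langle L^2,\dots,L^2\big\rangle_{g,m,d}\;q^d\,\frac{t^m}{m!},\qquad q=e^x .
\]
We claim that
\begin{equation}\label{potential}
\Gamma_g(q,t)\,=\,\sum_{d\geq1}\frac{\deg V_{d,g}}{(3d+g-1)!}\;q^d\,t^{3d+g-1}\;\E\,e^{stF},
\end{equation}
where the expectation in the $d$-th term is taken over $V_{d,g}$. Indeed, send a stable map to its image cycle and the images of its marked points. This is an equivariant morphism $\overline M_{g,m}(\cp^2,d)\to\D_d\times(\cp^2)^m$. If the distinct components of the cycle have degrees $d_i$ and geometric genera $g_i$, then $\sum d_i\leq d$ and $\sum g_i\leq g$. Such cycles depend on $\sum(3d_i+g_i-1)$ parameters. This is less than $3d+g-1$ unless the cycle is reduced and irreducible of genus $g$. Over a generic point of $(V_{d,g})_m$ there is one stable map, the normalization. It is an immersion with normal bundle of degree $3d+2g-2$, so it is unobstructed. Hence the equivariant virtual class pushes forward to $[(V_{d,g})_m]$, and \eqref{potential} follows from \eqref{DH}.

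\begin{proof}[Proof of Proposition \ref{recursion}]
The full genus zero potential $\Phi$ satisfies the WDVV equation \cite{Gi96}. Let the indices $0,1,2$ refer to the basis $1,L,L^2$. The class of the diagonal is
\[
1\otimes L^2+L\otimes L+L^2\otimes1-s^2\,1\otimes1 .
\]
We have $\Phi_{011}=1$, $\Phi_{012}=0$ and $\Phi_{022}=s^2$. So the WDVV equation for the insertions $(L,L,L^2,L^2)$ is
\[
\Phi_{222}+\Phi_{111}\Phi_{122}+s^2\Phi_{112}-s^4\,=\,\Phi_{112}^2 .
\]
The degree zero parts of $\Phi_{111},\Phi_{112},\Phi_{122},\Phi_{222}$ are $0,s^2,0,s^4$. With $\Gamma=\Gamma_0$, the equation becomes
\[
\Gamma_{ttt}\,=\,\Gamma_{xxt}^2-\Gamma_{xxx}\Gamma_{xtt}+s^2\,\Gamma_{xxt}.
\]
By \eqref{potential}, $\Gamma=\sum a_{d,k}\,s^{2k}q^dt^{3d-1+2k}$. Comparing coefficients and symmetrizing in the two indices gives \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
We use induction on $d+k$. There is nothing to prove for $k=0$, so let $k\geq1$. Put $\ell=3d-2$ and $\ell_i=3d_i-2$, so that $\ell_1+\ell_2=\ell-2$ and $n=\ell+1+2k$. Let $M$ denote the right hand side of \eqref{induct}.

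We first bound the sum in \eqref{rec}. It is empty for $d=1$, so assume $d\geq2$. The value of $b$ at $k_1=k_2=0$ is
\[
b_0\,=\,d_1^2\ell_2+d_2^2\ell_1+2d_1d_2 .
\]
We have $d_1n_2-d_2n_1=(d_2-d_1)+2(d_1k_2-d_2k_1)$. Expanding its square and discarding the square of the second summand, we find
\begin{align*}
b\,&\leq\,b_0+2d_1^2k_2+2d_2^2k_1-4(d_2-d_1)(d_1k_2-d_2k_1)\\
&\leq\,b_0+6\,(d_2^2k_1+d_1^2k_2).
\end{align*}
The last expression is positive and the $a_{d_i,k_i}$ are nonnegative, so we may now apply the induction hypothesis. By the binomial theorem,
\begin{align*}
\sum_{k_1+k_2=k}b\;a_{d_1,k_1}a_{d_2,k_2}\,&\leq\,\frac{a_{d_1}a_{d_2}}{k!}\Big(\frac{\ell-2}6\Big)^k\Big(b_0+6k\,\frac{d_2^2\ell_1+d_1^2\ell_2}{\ell-2}\Big)\\
&\leq\,\frac{b_0\,a_{d_1}a_{d_2}}{k!}\Big(\frac{\ell-2}6\Big)^k\Big(1+\frac{6k}{\ell-2}\Big).
\end{align*}
Bernoulli's inequality and $k\geq1$ give
\[
\Big(\frac{\ell-2}{\ell}\Big)^k\Big(1+\frac{6k}{\ell-2}\Big)\,\leq\,\frac{\ell-2+6k}{\ell-2+2k}\,\leq\,1+\frac{4k}{\ell}.
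\]
The case $k=0$ of \eqref{rec} says that $\frac12\sum d_1d_2b_0\,a_{d_1}a_{d_2}=(\ell+1)\ell(\ell-1)a_d$. Hence the second term on the right of \eqref{rec} is at most
\[
(\ell+1)(\ell+4k)(\ell-1)M\,\leq\,(\ell+1)(n-1)(n-2)M .
\]
Since $\ell\geq d$ and $n-1\geq3d$, the first term is at most
\[
d^2(n-2)\,\frac{6k}{\ell}\,M\,\leq\,2k\,(n-1)(n-2)M .
\]
These two bounds add up to $n(n-1)(n-2)M$, which proves \eqref{induct}. The last assertion follows because $\E\,e^{sF}=\sum_ka_{d,k}s^{2k}/a_d$.
\end{proof}

\subsection{Curves of higher genus}
This subsection is not needed for the results on rational curves. We follow the strategy of \cite{GTX}, now with an equivariant parameter and with bounds that are uniform in $g$. Constants denoted by $c_s$ depend only on $s$.

\begin{proof}[Proof of Theorem \ref{gauss_g}]
Fix a small $s>0$ and put $\rho=e^{x_0-s^2}$. By Theorem \ref{gauss} and \eqref{asymp}, the series $\Gamma_0$ converges near the closed polydisc $|q|\leq\rho$, $|t|\leq1$. It defines there a holomorphic family of equivariant quantum cohomology algebras.

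\smallskip
\emph{Step 1: the algebra at $(e^x,1)$ is semisimple for $x_0-2s\leq x\leq x_0-s^2$.}

We begin with the non-equivariant theory at $t=1$. Let $f(x)=\sum a_de^{dx}$. By \eqref{asymp}, the functions $f,f',f''$ are continuous on $(-\infty,x_0]$. The Euler vector field at this point is $\mathsf E=3\partial_x-\partial_t=3L-L^2$, and
\[
\mathsf E*L\,=\,3L^2+\alpha L+\beta,\qquad\mathsf E*L^2\,=\,\beta L+\gamma,
\]
where $\alpha=f''$, $\beta=6f''-2f'$ and $\gamma=27f''-27f'+6f$. Thus $\mathsf E*$ has trace $f''$, and modulo the unit vector field,
\[
\mathsf E*\mathsf E\,=\,(27+2f'-3f'')\,\partial_x-9\,\mathsf E .
\]
Let $\mathfrak d=\prod_{i<j}(u_i-u_j)^2$, where the $u_i$ are the eigenvalues of $\mathsf E*$. As $x\to-\infty$ we have $\mathfrak d\sim-3^9e^{2x}$. Where $\mathfrak d\neq0$, the $u_i$ are canonical coordinates and $\mathsf E^{*k}=\sum u_i^k\,\partial/\partial u_i$ \cite{Du}. So the vector fields $1$, $\mathsf E$ and $\mathsf E*\mathsf E$ multiply $\mathfrak d$ by $0$, $6$ and $4f''$ respectively. Hence, as in \cite{GTX}, we get a linear differential equation:
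\[
(27+2f'-3f'')\,\mathfrak d'\,=\,(54+4f'')\,\mathfrak d\qquad(x<x_0).
\]
As long as $27+2f'-3f''$ is positive, $|\mathfrak d|$ increases. At a first zero of this factor in $(-\infty,x_0)$ we would get $\mathfrak d=0$, which is absurd. So $|\mathfrak d|$ increases on the whole interval, and $\mathfrak d(x_0)\neq0$.

Now consider equivariant multiplication by $3L-L^2$ at $(e^x,1)$. The associated bilinear form has entries $3\Phi_{1ij}-\Phi_{2ij}$. The term $a_{d,k}s^{2k}e^{dx}$ occurs in the entries $(1,1)$, $(1,2)$, $(2,2)$ with the coefficients
\[
d^2(1-2k),\qquad dn(2-2k),\qquad n(n-1)(3-2k),
\]
where $n=3d-1+2k$, and it does not occur if $i$ or $j$ is zero. By \eqref{induct}, for $x\leq x_0-s^2$ the total contribution of the terms with $k\geq1$ is at most
\[
c\sum_dd^2a_de^{dx_0}\,\vartheta(ds^2),\qquad\text{where}\qquad\vartheta(y):=e^{-y}\sum_{k\geq1}\frac{k^3(y/2)^k}{k!}.
\]
The function $\vartheta$ is bounded on $[0,\infty)$ and vanishes at $0$. By dominated convergence, this contribution tends to zero with $s$. So, uniformly for $x$ in the stated interval, our operator tends to the matrix $\mathsf E*$ at $x_0$. For small $s$ it has distinct eigenvalues, which proves Step 1.

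\smallskip
\emph{Step 2: Givental's formula and its continuation.}

The algebra at the origin $(q,t)=(0,0)$ is semisimple, since $s\neq0$. We recall \cite[Section 1.3, Theorem 1 and Example 6]{Gi01}. Let $U$ be the diagonal matrix of canonical coordinates, let $\Psi$ be the matrix of normalized idempotents, and let $\Theta=\Psi^{-1}\dd\Psi$, which has zero diagonal. Define matrices $R_k$ by $R_0=1$ and
\begin{equation}\label{Rrec}
[\dd U,R_{k+1}]\,=\,\dd R_k+\Theta R_k ,
\end{equation}
with the following initial condition. At the origin, $\sum R_kz^k$ is diagonal with entries
\[
\exp\Big(-\sum_{j\geq1}\frac{B_{2j}}{2j(2j-1)}\sum_\chi(z/\chi)^{2j-1}\Big),
\]
where the $B_{2j}$ are Bernoulli numbers and $\chi$ runs over the tangent weights at a fixed point.

For $g\geq2$, the genus $g$ potential, which is $\Gamma_g$ plus a constant, is a finite sum over stable graphs of genus $g$ with additional legs. Each vertex carries an idempotent, and each half-edge and leg carries an exponent, which is at least $2$ on the legs. Up to automorphism factors and $O(g)$ factors that are norms of idempotents or their inverses, the weight of a graph is the product of:
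\begin{itemize}
\item the intersection number of $\psi$-classes with the given exponents, for each vertex;
\item a signed sum of $O(k+l+1)$ products of an entry of $R_i$ and an entry of $R_j$ with $i+j=k+l+1$, for each edge with exponents $(k,l)$;
\item a sum of three entries of $R_{k-1}$, up to sign, for each leg with exponent $k$.
\end{itemize}
For $g=1$, the differential of the potential is expressed in terms of $\dd U$, $R_1$ and the logarithmic differentials of the norms.

Equation \eqref{Rrec} determines the off-diagonal entries of $R_{k+1}$ by division, since at a semisimple point one of $q\partial_q$, $\partial_t$ does not annihilate $u_i-u_j$. The diagonal entries are then found by integrating $\dd(R_{k+1})_{ii}=-(\Theta R_{k+1})_{ii}$. Hence the $R_k$ converge near the origin, and the formula continues holomorphically along any path of semisimple points.

\smallskip
\emph{Step 3: the series $\Gamma_g$ converges at $(\rho,1)$ for every $g\geq1$.}

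Its coefficients are nonnegative by \eqref{potential}. Let $\rho_g$ be the radius of convergence of $\Gamma_g(q,1)$. From $|F|\leq2d$ and \eqref{asymp} we get $\rho_g\geq e^{x_0-2s}$. Suppose that $\rho_g\leq\rho$. The power series $r\mapsto\Gamma_g(\rho_gr,r)$ has radius of convergence one. The algebra at $(\rho_gr,r)$ is semisimple for $r=0$, and for $r=1$ by Step 1. So it is semisimple at all but finitely many points of the closed unit disc. Continue Givental's formula from $0$ to $1$ along a path in the disc that avoids these points. We find that the series extends holomorphically across $r=1$. This contradicts Pringsheim's theorem, so $\rho_g>\rho$.

\smallskip
\emph{Step 4: $\Gamma_g(\rho,1)\leq g^{c_sg}$ for $g\geq2$.}

Fix a smooth embedded path of semisimple points from the origin to $(\rho,1)$ in the polydisc. Then $\Gamma_g(\rho,1)$ is the difference of the values of the graph sum at its two ends. Let $m_k(r)$ be the supremum of $|R_k|$ on the $r$-neighbourhood of the path, for $r\leq r_0$ with $r_0$ small. The Bernoulli numbers satisfy $|B_{2j}|\leq(2j)!$, so $|R_k|\leq c_s^k\,k!$ at the origin. By \eqref{Rrec} and Cauchy's estimate, for $0<\epsilon<r$,
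\[
m_{k+1}(r-\epsilon)\,\leq\,\frac{c_s}{\epsilon}\,m_k(r)+c_s^{k+1}(k+1)!\,.
\]
Iterating $k$ times with $\epsilon=r_0/2k$ gives $|R_k|\leq(c_sk)^k$ on the path.

A graph with nonzero weight has at most $2g-2$ vertices, $3g-3$ edges and $3g-3$ legs, and its exponents add up to at most $6g-6$. So there are at most $g^{cg}$ decorated graphs, and for each of them the edge, leg and norm factors have product at most $g^{c_sg}$. Every $\psi$-intersection number on $\overline M_{g',m}$ is at most $(3/2)^{m-1}(6g'+2m-5)!!$, by \cite[Proposition 1.2]{Ag}. So the vertex factors have product at most $g^{cg}$. This proves Step 4.

\smallskip
Each term of \eqref{potential} at $(q,t)=(\rho,1)$ is at most $\Gamma_g(\rho,1)$. This is finite for $g\leq1$, and is bounded by Step 4 for $g\geq2$. The theorem follows.
\end{proof}

\section{An equidistribution criterion}\label{criterion}

We now show that the single function $F$ controls the whole curve.

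\begin{thm}\label{crit}
Let $Z\subset\D_d$ be an irreducible $SU(3)$-invariant closed subvariety whose general member is reduced. For every smooth real $2$-form $\eta$ and every integer $k\geq1$, a random curve of $Z$ satisfies
\[
\|\Delta_\eta\|_{2k}\,\leq\,c\,\|\eta\|_{C^2}\Big(\frac{k\,\|F\|_k}{d}\Big)^{1/2}.
\]
\end{thm}

Since $F/d=\Delta_{2h\omega}$, a sequence of such families equidistributes \emph{if and only if} $F/d\to0$ in probability.

\begin{proof}
The Poisson bracket of the K\"ahler form $H$ satisfies
\[
\{A,B\}\,H^n=n\,\dd A\wedge\dd B\wedge H^{n-1}\qquad\text{and}\qquad|\{A,B\}|\leq|\dd A|_H\,|\dd B|_H .
\]
By \eqref{moment}, $X_\xi B=\{B,F_\xi\}$. Let $G$ and $B$ be tautological functions. Applying Lemma \ref{basic}(ii) to the form $GF_\xi\,\dd B\wedge H^{n-1}$, we obtain
\begin{equation}\label{ward}
\E\big[G\cdot X_\xi B\big]\,=\,\E\big[F_\xi\cdot\{G,B\}\big].
\end{equation}
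Take $B=\pi_*\eta$ and $A=X_\xi B=\pi_*(\mathcal L_{X_\xi}\eta)$, where $\mathcal L$ is the Lie derivative. We let $\xi$ range over a fixed bounded set, large enough that the time one flows of the $X_\xi$ give the action of all of $SU(3)$. Since $\dd B=\pi_*(\dd\eta)$ and $\dd A=\pi_*(\mathcal L_{X_\xi}\dd\eta)$, Lemma \ref{basic}(i) gives
\[
|\{A,B\}|\,\leq\,c\,d\,\|\eta\|_{C^2}^2
\]
at every point of $Z^\circ$. Put $G=A^{2k-1}$ in \eqref{ward}. By H\"older's inequality,
\[
\|A\|_{2k}^{2k}\,=\,(2k-1)\,\E\big[F_\xi\,A^{2k-2}\{A,B\}\big]\,\leq\,c\,k\,d\,\|\eta\|_{C^2}^2\,\|F_\xi\|_k\,\|A\|_{2k}^{2k-2}.
\]
The conjugates of $\mathrm{diag}(1,0,-1)$ span the traceless Hermitian matrices, and the law of the curve is $SU(3)$-invariant. So $\|F_\xi\|_k\leq c\|F\|_k$, and therefore
\begin{equation}\label{Abound}
\|A\|_{2k}\,\leq\,c\,\|\eta\|_{C^2}\big(k\,d\,\|F\|_k\big)^{1/2}.
\end{equation}

Let $\phi_t$ be the flow of $X_\xi$. Then $\pi_*(\phi_1^*\eta)-\pi_*\eta=\int_0^1A\circ\phi_t\,\dd t$. By invariance of the law, this difference also obeys the bound \eqref{Abound}. Averaging over $\phi_1\in SU(3)$, so does $\pi_*\bar\eta-\pi_*\eta$, where $\bar\eta$ is the average of $\eta$. An invariant $2$-form on $\cp^2$ is a multiple of $\omega$, so $\bar\eta=(\int\eta\wedge\omega)\,\omega$. Hence $\pi_*\eta-\pi_*\bar\eta=d\cdot\Delta_\eta$, and the theorem follows.
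\end{proof}

\section{Curves with prescribed singularities}\label{singular}

\subsection{A weighted B\'ezout inequality}
Let $Y\subset\D_d$ be a $T$-invariant irreducible closed subvariety of dimension $n$. For real $\tau$ with $|\tau|\leq1/(4d)$, define
\[
\deg_\tau Y\,:=\,\sum_{j\geq0}\tau^j\int_Y\zeta^{n+j}\,\Big|_{s=1},
\]
and extend this linearly to cycles. It is a normalization of the equivariant multiplicity \cite{Br} of the cone over $Y$.

A fixed point has $\deg_\tau=(1-\chi\tau)^{-1}$, where $\chi$ is its weight and $|\chi|\leq d$. Suppose $n\geq1$, and let $P$ be a homogeneous polynomial of degree $p\geq1$ on $\D_d$ that is a $T$-eigenvector and does not vanish on $Y$. Its divisor has class $p\zeta-\chi s$ with $|\chi|\leq pd$. Since $\int_Y\zeta^{n-1}=0$, we have
\begin{equation}\label{cut}
\deg_\tau\big(Y\cdot\mathrm{div}P\big)\,=\,(p-\chi\tau)\,\deg_\tau Y
\end{equation}
as power series in $\tau$. Taking $P$ to be a coordinate and using induction on $n$, we see that $\deg_\tau Y$ converges and is positive. If the general member of $Y$ is reduced, then \eqref{DH} gives
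\begin{equation}\label{degtau}
\deg_\tau Y\,=\,\deg Y\cdot\E\,(1-\tau F)^{-n-1}.
\end{equation}

\begin{lmm}\label{bezout}
Let $\mathcal B\subset\D_d$ be the zero set of homogeneous polynomials of degree at most $p$. Let $Y'$ be an irreducible closed subvariety, and let $Y$ be an irreducible component of $Y'\cap\mathcal B$, of codimension $j$ in $Y'$. Then $\deg Y\leq p^j\deg Y'$. If $\mathcal B$ and $Y'$ are $T$-invariant, then $\deg_\tau Y\leq(2p)^j\deg_\tau Y'$.
\end{lmm}

\begin{proof}
If $j>0$, some homogeneous $P$ of degree at most $p$ vanishes on $\mathcal B$ and not on $Y'$. In the invariant case we can take $P$ to be an eigenvector. Replace $Y'$ by a component of $Y'\cdot\mathrm{div}P$ that contains $Y$, and use induction on $j$. The estimates follow from B\'ezout's theorem, and from \eqref{cut} together with the positivity of $\deg_\tau$.
\end{proof}

\subsection{Comparison with the Severi variety}
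Let $Z$ be an equisingular family of degree $d$, genus $g$ and weight $w$. It is invariant under the connected group $PGL(3,\mathbb C)$. Put
\[
d_0\,:=\,3w+2g+1\qquad\text{and}\qquad\Lambda\,:=\,(1+g+w)\log d .
\]

\begin{prp}\label{compare}
Suppose that $d\geq2d_0$. Then $\dim Z\geq3(d-d_0)-2$, and
\[
\deg Z\,\geq\,e^{-c\Lambda}N_d,\qquad\qquad\deg_\tau Z\,\leq\,e^{c\Lambda}\deg_\tau V_{d,g}.
\]
\end{prp}

The proof uses two lemmas. Let $\mathcal B_{d,\mu}\subset\D_d$ be the set of points at which the discriminant hypersurface has multiplicity at least $\mu$. It is defined by partial derivatives of the discriminant, which have degree less than $3d^2$.

\begin{lmm}\label{disc}
Let $C$ be a reduced irreducible curve whose Milnor numbers add up to $\mu$. Near $C$, the set $\mathcal B_{d,\mu}$ consists of the curves with the same list of topological types as $C$.
\end{lmm}

\begin{proof}
The multiplicity of the discriminant at a reduced curve is the sum of its Milnor numbers \cite{Di}. By semicontinuity, this sum is constant on $\mathcal B_{d,\mu}$ near $C$. In a deformation with constant total Milnor number, a singular point cannot split \cite{Le}. A deformation of a plane curve singularity with constant Milnor number has constant topological type \cite{LR}. Conversely, the topological type determines the Milnor number.
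\end{proof}

\begin{lmm}\label{bubble}
Let $r=d-d_0\geq1$. There are a curve $C_0\in\D_{d_0}$ and a point $v\in\cp^2$ such that $C_0+R$ lies in $Z$ for a general rational curve $R$ of degree $r$ through $v$.
\end{lmm}

\begin{proof}
Let $C$ be a general member of $Z$, and let $\Sigma$ be its normalization. The map $\Sigma\to\cp^2$ is given by a triple $\varphi_0\in H^0(\Sigma,\mathcal M)^3$, where $\mathcal M$ is a line bundle of degree $d$.

We define an effective divisor $A$ on $\Sigma$, supported over the non-nodal singular points. The coefficient of a branch is $2$ plus the sum of its multiplicities at the points blown up in the resolution. Then $\deg A\leq3w$. If two parametrized branches agree modulo $z^N$, and one has multiplicity $m<N$, then so does the other, and their strict transforms agree modulo $z^{N-m}$. Hence for any triple in the affine space
\[
\mathcal A\,:=\,\varphi_0+H^0(\mathcal M(-A))^3,
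\]
the branches at the points of $A$ have the same resolution as those of $\varphi_0$, with the same multiplicities.

Let $\varphi\in\mathcal A$ be close to $\varphi_0$. It is birational onto its image. That image has branches forming singularities of the same types as the non-nodal ones of $C$, and two transversal branches near each node of $C$. These already account for the total $\delta$-invariant $\binom{d-1}{2}-g$, so there are no further singular points or branches. Thus the image lies in $Z$. Since $\mathcal A$ is irreducible, $\varphi_*[\Sigma]\in Z$ for every $\varphi\in\mathcal A$ without base points.

Pick a point $y\in\Sigma$ outside $A$, with a local coordinate $z$ and a local trivialization of $\mathcal M$. The bundle $\mathcal M(-A-ry)$ has degree at least $2g+1$, so it is nonspecial and globally generated. This has two consequences. First, there is a triple $\varphi_1\in\mathcal A\cap H^0(\mathcal M(-ry))^3$, and a general one has no base points as a triple of sections of $\mathcal M(-ry)$. Let $C_0$ be its image cycle, and write $\varphi_1=vz^r+O(z^{r+1})$ with $v\in\mathbb C^3\setminus\{0\}$. Second, for $0\leq j<r$ there are sections $\sigma_j\in H^0(\mathcal M(-A))$ with $\sigma_j=z^j+O(z^r)$.

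For general vectors $v_0,\dots,v_{r-1}\in\mathbb C^3$, consider
\[
\varphi^\epsilon\,:=\,\varphi_1+\sum_{j<r}\epsilon^{r-j}\,v_j\,\sigma_j\,\in\,\mathcal A .
\]
As $\epsilon\to0$, the associated map tends to that of $\varphi_1$ away from $y$, while $\epsilon^{-r}\varphi^\epsilon(\epsilon u)$ tends to $vu^r+\sum_{j<r}v_ju^j$. The latter parametrizes a general rational curve $R$ of degree $r$ through $v$. So every limit of the image cycles contains $C_0+R$, which already has degree $d$. Hence $\varphi^\epsilon$ has no base points for small $\epsilon\neq0$, and its image tends to $C_0+R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Let $W\subset Z$ be the closure of the set of cycles $C_0+R$ of Lemma \ref{bubble}. The map $R\mapsto C_0+R$ is a linear embedding of $\D_r$ in $\D_d$. So $W$ is irreducible of dimension $3r-2$ and degree $N_r$. This gives the bound on $\dim Z$. Moreover $W\subset Z\subset V_{d,g}$, and $W$ has codimension $j=3d_0+g+1$ in $V_{d,g}$.

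By Lemma \ref{disc}, $Z$ is an irreducible component of $V_{d,g}\cap\mathcal B_{d,\mu}$ for a suitable $\mu$. Lemma \ref{bezout} gives $\deg_\tau Z\leq(6d^2)^j\deg_\tau V_{d,g}$, which is the second inequality.

Next apply Lemma \ref{disc} to a nodal rational curve of degree $r$, which has $\mu'=\binom{r-1}{2}$ nodes. It shows that $W$ is an irreducible component of
\[
\mathcal B\,:=\,\big\{C_0+R\ :\ v\in R,\ R\in\mathcal B_{r,\mu'}\big\},
\]
and hence of $Z\cap\mathcal B$. The set $\mathcal B$ is defined by equations of degree at most $3d^2$. Lemma \ref{bezout} gives $N_r\leq(3d^2)^j\deg Z$. Finally, $N_d\leq(cd)^{3d_0}N_r$ by \eqref{asymp}, since $r\geq d/2$. This proves the first inequality.
\end{proof}

\subsection{Proofs of the main results}
Assume $d\geq2d_0$. Let $0<\theta\leq1/4$ and $\tau=\theta/d$, so that $|\tau F|\leq2\theta$. We use \eqref{degtau} together with the inequalities
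\[
e^y\,\leq\,(1-y)^{-1}\,\leq\,e^{y+y^2}\qquad(|y|\leq1/2).
\]
Since $\dim Z+1\geq d$ and $\dim V_{d,g}+1\leq4d$, we obtain
\[
\deg_\tau Z\,\geq\,\deg Z\cdot\E_Z\,e^{\theta F},\qquad\deg_\tau V_{d,g}\,\leq\,e^{16\theta^2d}\,\deg V_{d,g}\cdot\E_{V_{d,g}}\,e^{4\theta F}.
\]
By \eqref{asymp} we have $(3d+g-1)!\,e^{-dx_0}\leq e^{c\Lambda}N_d$. Combining Proposition \ref{compare} with Theorem \ref{gauss_g} for $s=4\theta$, we get, for every sufficiently small $\theta>0$,
\begin{equation}\label{key}
e^{-c\Lambda}N_d\,\leq\,\deg Z\,\leq\,\deg Z\cdot\E_Z\,e^{\theta F}\,\leq\,e^{32\theta^2d+c_\theta\Lambda}\,N_d ,
\end{equation}
where $c_\theta$ depends only on $\theta$. If $g=0$, we use Theorem \ref{gauss} instead; then \eqref{key} holds for all $\theta\leq1/4$, and $c_\theta$ is an absolute constant. By Markov's inequality and the symmetry of $F$, after enlarging $c_\theta$,
\begin{equation}\label{tail}
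\mathrm{Prob}_Z\big(|F|\geq\delta d\big)\,\leq\,2\exp\big(c_\theta\Lambda+32\theta^2d-\theta\delta d\big).
\end{equation}

\begin{proof}[Proof of Main Theorem \ref{main}]
The hypothesis says that $\Lambda=o(d)$; in particular $d\geq2d_0$ for large $d$. Given $\delta>0$, fix a small $\theta\leq\delta/64$. The right hand side of \eqref{tail} tends to zero. Since $|F|\leq2d$, it follows that $\|F\|_1/d\to0$. Theorem \ref{crit} now gives $\|\Delta_\eta\|_2\to0$ for every smooth $\eta$. Continuous forms follow by approximation, because $|\Delta_\eta|\leq c\|\eta\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
By Theorem \ref{crit}, it suffices to show that
\[
\|F\|_k\,\leq\,c\,\big(k\,d\,(1+w\log d)\big)^{1/2}.
\]
If $w=0$, then $Z=V_{d,0}$ and this follows from Theorem \ref{gauss}. If $d<2d_0$, it follows from $|F|\leq2d$. In the remaining case, take $\theta=\delta/64$ in \eqref{tail}, for $0<\delta\leq2$. The probability that $|F|\geq\delta d$ is then at most $2\exp(c\Lambda-\delta^2d/128)$. Integrating this bound gives $\|F\|_k\leq c\sqrt{d(\Lambda+k)}$. Since $\Lambda\leq2w\log d$, we are done.
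\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
If $\Lambda=o(d)$, then \eqref{key} shows that the upper limit of $\frac1d|\log(\deg Z/N_d)|$ is at most $32\theta^2$ for every small $\theta$. So it is zero. If $g=0$, we may let $\theta\to0$ in \eqref{key}, which gives $|\log(\deg Z/N_d)|\leq c\Lambda$. This is the second assertion when $w\geq1$. When $w=0$ we have $\deg Z=N_d$.
\end{proof}

\subsection{A few remarks regarding the hypotheses}\label{remarks}
Some bound on the weight is necessary. Suppose that $C$ has a point of multiplicity $m\geq\delta d$. By Lelong's inequality, $\frac1d[C]$ has mass at least $c\delta r^2$ in a ball of small radius $r$ around that point. The current $\omega$ has mass $O(r^4)$ there. So such curves stay outside a fixed weak neighbourhood of $\omega$.

On the other hand, the law of the points need not be exactly invariant.

\begin{prp}
Main Theorem \ref{main} remains true if the points have law $\varrho_d\,\omega^2$, where the smooth densities $\varrho_d$ lie between two fixed positive constants and $\varrho_d\,\omega^2\to\omega^2$ weakly.
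\end{prp}

\begin{proof}
Let $\gamma$ be the coexact $3$-form with $\dd\gamma=(\varrho_d-1)\omega^2$. As $d\to\infty$, it tends weakly to zero and stays bounded in the Sobolev space $W^{1,5}$. Hence $\|\gamma\|_\infty\to0$. For $0\leq t\leq1$ put $H_t=H+t\,\dd\pi_*\gamma$. Then $H_t\geq\varrho H$, where $\varrho>0$ is the lower bound for the densities. As in Lemma \ref{basic}(iii), $H_t^n/\deg Z$ is a probability measure, and for $t=1$ it is the law of the new random curve. For smooth $\eta$, Lemma \ref{basic}(ii) gives
\[
\frac{\partial}{\partial t}\int\Delta_\eta^2\,H_t^n\,=\,-2n\int\Delta_\eta\,\dd\Delta_\eta\wedge\pi_*\gamma\wedge H_t^{n-1}.
\]
By Lemma \ref{basic}(i), this is at most $c\varrho^{-1}\|\eta\|_{C^1}^2\|\gamma\|_\infty\deg Z$ in absolute value. So the second moments of $\Delta_\eta$ under the two laws differ by $o(1)$.
\end{proof}

We have not determined what happens for a fixed non-uniform law of the points, and we do not claim that the exponent $1/4$ in Theorem \ref{rate} is optimal.

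\section{Low degree checks}

Let $N_d':=(3d+1)!\,a_{d,1}$. By \eqref{DH}, this is the integral of $\zeta^{3d+1}$ over $V_{d,0}$ at $s=1$. Starting from $a_{1,0}=1/2$, the recursion \eqref{rec} gives the following values:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ & $1$ & $2$ & $3$ & $4$\\
\hline
$N_d$ & $1$ & $1$ & $12$ & $620$\\
\hline
$N_d'$ & $1$ & $5$ & $180$ & $20780$\\
\hline
$\E F^2$ & $1/6$ & $5/21$ & $1/3$ & $1039/2418$\\
\hline
\end{tabular}
\end{center}
The last row is consistent with the bound $\E F^2\leq d-2/3$ from Theorem \ref{gauss}.

The first three values of $N_d'$ can be found without the recursion. The weights $\chi$ of the monomials of degree $d$ add up to zero, so the integral of $\zeta^{\dim\D_d+2}$ over $\D_d$ is $\frac12\sum\chi^2$. For $d=1,2,3$ this equals $1$, $5$ and $15$. For $d\leq2$ we have $V_{d,0}=\D_d$. The variety $V_{3,0}$ is the discriminant, whose equivariant class is $12\zeta$. We obtain $1$, $5$ and $12\cdot15=180$, in agreement with the table.

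\end{document}
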